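\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dO}{{\partial\Omega}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[The random vortex method]{The random vortex method for 2D viscous flows \\ in exterior domains}
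\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chorin's random vortex method represents a viscous flow past an obstacle by vortices which are created on the wall, carried by the fluid and displaced by a random walk. Its convergence has been known since the 1980s in the whole plane, where no vortex is created. With a no-slip wall, the strength of each new vortex depends on the random positions of all the earlier ones, and the convergence of the particle algorithm has remained open.

We prove convergence outside any smooth simply connected obstacle, on any bounded time interval and for data of any size, including an impulsive start. The vorticity, the time and the wall are all discretized, and polynomially many vortices in the inverse of the time step $h$ suffice. For compatible data, the $L^2$ error is $\mathcal{O}(h^{1/4})$ with overwhelming probability. The new vortices are those by which Ars\'enio, Dormy and Lacave replace the boundary of an ideal flow. Only impermeability is imposed on them. The no-slip condition appears in the limit because their creation is, up to small errors, an orthogonal projection for the kinetic energy.
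\end{abstract}

\maketitle

\tableofcontents

The vorticity in a flow past a solid body is produced at the surface of the body. A particle method for such a flow must therefore emit new particles there, at a rate which is dictated by the particles already present. In 1973, Chorin \cite{Ch} proposed an algorithm of this kind, which became one of the classical tools of computational fluid dynamics. The purpose of this article is to prove that it converges to the solution of the Navier--Stokes equations with the no-slip condition, outside a smooth obstacle in the plane.

\section{The Navier--Stokes equations in exterior domains}

Let $\cC\subset\R^2$ be the closure of a bounded simply connected domain with $C^\infty$ boundary, and let $\Omega=\R^2\setminus\cC$. We denote by $n$ the unit normal pointing into $\Omega$ and by $\tau=n^\perp$ the unit tangent, where $(x_1,x_2)^\perp=(-x_2,x_1)$. A fluid with viscosity $\nu>0$ and velocity $U\in\R^2$ at infinity obeys
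\begin{equation}\label{NS}
\left\{
\begin{array}{lcl}
\partial_t u+u\cdot\nabla u-\nu\Delta u+\nabla p=0 & \text{in} & (0,\infty)\times\Omega,\\
\dv u=0 & \text{in} & (0,\infty)\times\Omega,\\
u=0 & \text{on} & (0,\infty)\times\dO,\\
u\to U & \text{as} & |x|\to\infty,\\
u(0,\cdot)=u_0 & \text{in} & \Omega.
\end{array}
\right.
\end{equation}
The vorticity $\omega=\curl u=\partial_1u_2-\partial_2u_1$ satisfies
\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega\quad\text{in }(0,\infty)\times\Omega,
\end{equation}
but it has no local boundary condition. In the whole plane, a velocity is recovered from its curl by convolution with the Biot--Savart kernel
\[
K(x)=\frac{x^\perp}{2\pi|x|^2}.
\]

Solutions of \eqref{NS} are always extended by zero to $\cC$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, and $\|\cdot\|$ and $\ip{\cdot,\cdot}$ for the norm and the scalar product of $L^2(\R^2)$. Sobolev norms are taken over $\R^2$ unless a domain is indicated. Let $L^2_\sigma$ be the space of solenoidal fields in $L^2(\R^2)$, and set
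\[
\cH=\{w\in L^2_\sigma:\ w=0\text{ in }\cC\},\qquad
\cA=\{w\in U+L^2_\sigma:\ w=0\text{ in }\cC\}.
\]
These fields are tangent to $\dO$, but they may slip along it. Let $\Pi$ and $P$ be the orthogonal projections onto $L^2_\sigma$ and $\cH$. The second one is the Helmholtz projection of $\Omega$. Thus $\Phi-P\Phi$ is a gradient in $\Omega$ and, by elliptic regularity for the Neumann problem,
\begin{equation}\label{helmholtz}
\|P\Phi\|_{H^m(\Omega)}\leq C\|\Phi\|_{H^m(\Omega)},\qquad m=1,2.
\end{equation}
The projection onto the affine space $\cA$ is $P_\cA v=w_*+P(v-w_*)$, for any $w_*\in\cA$.

We use two classical facts about \eqref{NS}; see \cite{La,So}. (The case $U\neq0$ is treated by subtracting a smooth element of $\cA$ which vanishes near $\cC$ and equals $U$ outside a ball.) Let $T>0$.
\begin{enumerate}
\item[(a)] For every $u_0\in\cA$, there is a unique solution $u\in C([0,T];\cA)$ such that $\nabla u\in L^2((0,T)\times\R^2)$. It depends continuously on $u_0$ in $C([0,T];\cA)$, and
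\begin{equation}\label{energy}
\sup_{0\leq t\leq T}\|u(t)-U\|+\|\nabla u\|_{L^2((0,T)\times\R^2)}
\end{equation}
is bounded in terms of $\|u_0-U\|$.
\item[(b)] If, in addition, $u_0-U\in H^2(\Omega)$ and $u_0=0$ on $\dO$, then
\[
u-U\in L^\infty(0,T;H^2(\Omega)),\qquad
\partial_tu\in L^\infty(0,T;L^2(\Omega))\cap L^2(0,T;H^1(\Omega)).
\]
We then call $u$ a \emph{strong solution}. Such data are dense in $\cA$.
\end{enumerate}

Throughout, the initial vorticity $\omega_0$ is smooth and compactly supported in $\overline\Omega$. We extend it to a function in $C_c^\infty(\R^2)$ with zero integral, and we take
\begin{equation}\label{data}
u_0=P_\cA(U+K*\omega_0).
\end{equation}
This is the only element of $\cA$ whose curl in $\Omega$ is $\omega_0$. It need not vanish on $\dO$. For instance, $\omega_0=0$ describes an impulsively started obstacle.

\section{The random vortex method}

In the whole plane, \eqref{vort} governs the law of particles which move with the fluid and undergo a Brownian motion. The random vortex method simulates finitely many of them. Its convergence was established by Marchioro and Pulvirenti \cite{MP}, Goodman \cite{Go} and Long \cite{Lo}; see \cite{FHM} for the kernel without regularization.

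In the presence of a wall, Chorin \cite{Ch} followed the physical picture of Lighthill \cite{Li}. At each time step, the slip of the fluid is converted into new vortices, which then diffuse like the others. This procedure was formalized as a product formula in \cite{CHMM}. Benfatto and Pulvirenti \cite{BP} proved the convergence of such a formula in the half-plane, and splitting schemes in general domains were analyzed in \cite{BG,YZ}. These results concern the splitting in time, each substep being a partial differential equation which is solved exactly. As for particles, Hald \cite{Ha} treated a one-dimensional model with creation of vorticity. Jourdain and M\'el\'eard \cite{JM} and Grotto, Luongo and Maurelli \cite{GLM} obtained \eqref{vort} from particle systems in bounded domains when the flux of vorticity through the wall is prescribed in advance. We know of no earlier convergence proof for a random vortex algorithm for \eqref{NS} in which the creation is determined by the computed flow. We refer to \cite[Chapter~6]{CK} for a general account of vorticity boundary conditions.

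The difficulty lies in this feedback. A vortex close to the wall calls for new vortices of comparable total strength, so that estimates on the total variation of the vorticity lose a fixed factor at every time step.

Our starting point is the work of Ars\'enio, Dormy and Lacave \cite{ADL} on ideal flows. They replace the obstacle by fixed point vortices on $\dO$, whose strengths make the flow tangent at the midpoints between them, and they prove that the resulting linear system is stable. The vortex sheet approximated in this way also cancels the velocity inside the obstacle, and its density is the slip. These boundary vortices are therefore the ones that Chorin's algorithm has to release. We show that creating them amounts to applying $P_\cA$, and this gives a stability estimate which loses nothing from one step to the next.

\subsection{Creation and motion of the vortices}

The parameters are a time step $h$, a blob radius $\eps$ and an integer $N$. We set $t_k=kh$. Fix a radial function $\rho\in C_c^\infty(\R^2)$ which is nonnegative, has integral one and is supported in the unit disk, and let
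\[
\rho_\eps=\eps^{-2}\rho(\cdot/\eps),\qquad K_\eps=K*\rho_\eps.
\]
Given a counterclockwise arc-length parametrization $l$ of $\dO$, with $L=|\dO|$, the mesh is
\[
s_j=\frac{(j-1)L}N,\quad \tilde s_j=\frac{(j-\frac12)L}N,\quad x_j=l(s_j),\quad\tilde x_j=l(\tilde s_j),\qquad 1\leq j\leq N.
\]

The state at time $t_k$ is a finite signed combination $\xi^k$ of Dirac masses in $\Omega$. Initially, we draw $N$ independent points $X_i$ with density proportional to $\one_\Omega|\omega_0|$, and we give them the strengths $N^{-1}\|\omega_0\|_{L^1(\Omega)}\operatorname{sgn}\omega_0(X_i)$. If $\omega_0=0$ in $\Omega$, we take $\xi^0=0$. One step of the algorithm consists of three operations.

\medskip
\noindent\emph{Creation.} We solve the linear system
\begin{equation}\label{system}
\begin{aligned}
&\sum_{j=1}^N\Gamma_j^k\,K(\tilde x_i-x_j)\cdot n(\tilde x_i)=-\left(U+K_\eps*\xi^k\right)(\tilde x_i)\cdot n(\tilde x_i),\quad 1\leq i\leq N-1,\\
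&\sum_{j=1}^N\Gamma_j^k=-\xi^k(\Omega),
\end{aligned}
\end{equation}
and we define the vorticity and the velocity computed at time $t_k$ by
\begin{equation}\label{computed}
\mu^k=\xi^k+\sum_{j=1}^N\Gamma^k_j\delta_{x_j},\qquad b^k=U+K_\eps*\mu^k.
\end{equation}

\noindent\emph{Motion.} Each vortex of $\mu^k$, old or new, keeps its strength and moves from its position $X$ to
\[
X+hb^k(X)+\sqrt{2\nu h}\,Z,
\]
where the $Z$'s are standard Gaussian vectors, independent of each other and of the past.

\smallskip
\noindent\emph{Absorption.} The vortices which land in $\cC$ are discarded. The others form $\xi^{k+1}$.
\medskip

Let $G_t$ denote both the heat kernel $(4\pi\nu t)^{-1}e^{-|x|^2/4\nu t}$ and the convolution with it. We attach to the algorithm the smooth vorticities
\begin{equation}\label{mean}
\omega^0=\omega_0,\qquad \omega^{k+1}=G_h\left[\Theta^k_\#\mu^k\right],\qquad\text{where }\Theta^k(x)=x+hb^k(x)
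\end{equation}
and $\#$ denotes the image of a measure. They are Schwartz functions with zero integral, since $\mu^k$ has zero mass. The expectation of $\xi^k$, given the previous steps, is $\one_\Omega\omega^k$.

\subsection{Convergence of the random vortex approximation}

Our main result is the following.

\begin{theorem}\label{main}
There exists $c_0\in(0,1]$, depending only on $\Omega$, $\nu$ and $\rho$, with the following property. Let $U$, $\omega_0$ and $T>0$ be given, let $u$ be the solution of \eqref{NS} with the data \eqref{data}, and consider parameters such that
\begin{equation}\label{parameters}
N^{-1/20}\leq\eps\leq c_0\sqrt h.
\end{equation}
Then \eqref{system} is uniquely solvable when $h$ is small, and the following holds for every $p\geq1$.
\begin{enumerate}
\item[(i)] For every $\alpha>0$, there are $h_0,C>0$ such that, for $h\leq h_0$,
\[
\mathbb P\left(\max_{t_k\leq T}\|b^k-u(t_k)\|>\alpha\right)\leq CN^{-p}.
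\]
\item[(ii)] If $u_0=0$ on $\dO$, there are $h_0,C>0$ such that, for $h\leq h_0$,
\[
\max_{t_k\leq T}\|b^k-u(t_k)\|+\Big(h\sum_{t_k\leq T}\|\omega^k-\curl u(t_k)\|^2_{L^2(\Omega)}\Big)^{1/2}\leq Ch^{1/4}
\]
with probability at least $1-CN^{-p}$.
\end{enumerate}
\end{theorem}

By the Borel--Cantelli lemma, the convergence is almost sure along any sequence of parameters satisfying \eqref{parameters} for which $h\to0$ and $N$ is strictly increasing. The algorithm uses at most $N(2+T/h)$ vortices, which is $\mathcal O(h^{-11})$ for the cheapest choice in \eqref{parameters}.

The proof occupies the rest of the article. In Section \ref{sec:rep}, we identify the creation of a continuous sheet with the projection $P_\cA$ and we measure the effect of the blobs on it. In Section \ref{sec:solve}, we compare the solution of \eqref{system} with this sheet. Section \ref{sec:stab} contains the main estimate, which is deterministic. Probability enters only in Section \ref{sec:proof}, where we conclude. Appendix \ref{app} collects some properties of the heat kernel.

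\begin{remark}
In \cite{Ch}, sources on the wall first cancel the normal velocity, and the remaining slip is then turned into vortices. Before discretization, this yields the same sheet as the single integral equation underlying \eqref{system}; see \eqref{sheet} below. The use of one boundary integral equation is customary in later implementations \cite{KLP,CK}, and this is the version that we analyze.
\end{remark}

\begin{remark}
If transport and discretization are ignored, and $U=0$, the algorithm reduces to the product $(PG_h)^k$. That such a product converges to the semigroup of the quadratic form restricted to the range of $P$, here the Stokes semigroup with the no-slip condition, is a case of Kato's product formula \cite{Ka}. We do not use this theorem, but it explains why the no-slip condition emerges.
\end{remark}

\begin{remark}
We have not tried to optimize the exponent $20$ in \eqref{parameters}, and we do not claim that the rate $h^{1/4}$ is optimal. The constants depend on $\nu$.
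\end{remark}

From now on, $0<\eps\leq\sqrt h\leq1$, and $C_0$ denotes various constants depending only on $\Omega$, $\nu$ and $\rho$.

\section{Representation formulas}\label{sec:rep}

\subsection{Boundary vortex sheets}

Let $g\delta_\dO$ be the measure with density $g$ on $\dO$. The normal component of $K*(g\delta_\dO)$ is continuous across $\dO$, where it equals $-\frac1{2\pi}Bg$, with
\[
Bg(x)=\operatorname{p.v.}\int_\dO\frac{x-y}{|x-y|^2}\cdot\tau(x)\,g(y)\,dy.
\]
We recall two facts from \cite[Section~3]{ADL}. First, the kernel of $B$ is, in arc-length variables,
\begin{equation}\label{kernel}
\frac\pi L\cot\frac{\pi(s-s')}L+r(s,s'),
\end{equation}
where $r$ is smooth and periodic. Second, $B$ maps $L^2(\dO)$ boundedly to the subspace $L^2_0(\dO)$ of functions with zero mean, and it is invertible on this subspace. Hence, for $f\in L^2_0(\dO)$ and $\gamma\in\R$, there is a unique density $g=S(f,\gamma)\in L^2(\dO)$ such that
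\[
K*(g\delta_\dO)\cdot n=-f\ \text{ on }\dO,\qquad\int_\dO g=\gamma.
\]
It satisfies
\begin{equation}\label{Sbound}
\|S(f,\gamma)\|_{H^m(\dO)}\leq C_0\left(\|f\|_{H^m(\dO)}+|\gamma|\right),\qquad 0\leq m\leq3.
\end{equation}
Indeed, the case $m=0$ is the invertibility of $B$. The other cases follow because, by \eqref{kernel}, $B$ is a multiple of the periodic Hilbert transform plus a smoothing operator.

\subsection{Creation as a projection}\label{sec:projection}

Let $\omega$ be a Schwartz function with zero integral, and set
\[
v=U+K*\omega,\qquad w=P_\cA v,\qquad g=w\cdot\tau\ \text{ on }\dO,
\]
the trace being taken from $\Omega$. Since $w-v$ is a gradient in $\Omega$ and $w=0$ in $\cC$, we have
\[
\curl w=\one_\Omega\omega+g\delta_\dO,\qquad\int_\dO g=\int_\dO v\cdot\tau=\int_\cC\omega.
\]
A field in $L^2_\sigma$ is determined by its curl, so that $w=U+K*(\one_\Omega\omega+g\delta_\dO)$. As $w\cdot n=0$ on $\dO$, it follows that
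\begin{equation}\label{sheet}
g=S\Big(\big(U+K*(\one_\Omega\omega)\big)\cdot n,\ \int_\cC\omega\Big).
\end{equation}
Thus, discarding the vorticity in $\cC$ and then adding the sheet which restores impermeability is exactly the projection $P_\cA$.

System \eqref{system} involves $K_\eps$ instead of $K$. We therefore introduce
\begin{equation}\label{bar}
\bar g=S\Big(\big(U+K_\eps*(\one_\Omega\omega)\big)\cdot n,\ \int_\cC\omega\Big),\qquad\bar\mu=\one_\Omega\omega+\bar g\delta_\dO.
\end{equation}
The measure $\bar\mu$ has zero mass. For $r>0$, let $\Sigma_r=\{x\in\Omega:\dist(x,\dO)<r\}$.

\begin{lemma}\label{leak}
One has $U+K*\bar\mu=w+\zeta$, where $\zeta\in L^2_\sigma$ is orthogonal to $\cH$ and
\[
\eps^{-1}\|\zeta\|+\eps^{-1/2}\|\bar g-g\|_{L^2(\dO)}\leq C_0\|\omega\|_{L^2(\Sigma_\eps)}.
\]
\end{lemma}

\begin{proof}
Since $\rho$ is radial, $K_\eps=K$ outside the disk of radius $\eps$, and $\|K_\eps-K\|_1\leq C_0\eps$. Consequently,
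\[
\bar g-g=S(z\cdot n,0),\qquad\text{where }z=(K_\eps-K)*(\one_{\Sigma_\eps}\omega).
\]
The field $z$ is solenoidal and satisfies
\[
\|z\|\leq C_0\eps\|\omega\|_{L^2(\Sigma_\eps)},\qquad\|\nabla z\|=\|\curl z\|\leq2\|\omega\|_{L^2(\Sigma_\eps)}.
\]
The bound on $\bar g-g$ follows from \eqref{Sbound} and $\|z\|_{L^2(\dO)}^2\leq C_0\|z\|\|z\|_{H^1}$.

The field $\zeta=K*((\bar g-g)\delta_\dO)$ is irrotational off $\dO$ and has no circulation around $\cC$. It is therefore a square-integrable gradient in each of $\Omega$ and $\cC$, and in particular it is orthogonal to $\cH$. Moreover, $\zeta+z$ is solenoidal and tangent to $\dO$, so that it is orthogonal to $\zeta$ in each of these two regions. Hence $\|\zeta\|\leq\|z\|$.
\end{proof}

We write $v^k$, $w^k$, $\bar\mu^k$, and so on, for the objects associated in this way with the vorticity $\omega^k$ of \eqref{mean}. Note that $w^0=u_0$.

\section{Solving system \eqref{system}}\label{sec:solve}

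\subsection{Approximation of a given sheet}

For $f_1,\dots,f_{N-1},\gamma\in\R$, consider the system
\begin{equation}\label{discrete}
\sum_{j=1}^N\Gamma_jK(\tilde x_i-x_j)\cdot n(\tilde x_i)=-f_i\quad(1\leq i\leq N-1),\qquad\sum_{j=1}^N\Gamma_j=\gamma.
\end{equation}
We rely on the following result, which is \cite[Proposition~4.7]{ADL} in our normalization. It is obtained there from a discrete Poincar\'e--Bertrand formula.

\begin{proposition}[Ars\'enio--Dormy--Lacave]\label{ADLprop}
There is $N_0$, depending only on $\Omega$, such that \eqref{discrete} has a unique solution for all $N\geq N_0$, and
\[
\Big(N\sum_{j=1}^N\Gamma_j^2\Big)^{1/2}\leq C_0\Big(\max_i|f_i|+|\gamma|+N^{-1/2}\Big|\sum_{i=1}^{N-1}f_i\Big|\Big).
\]
\end{proposition}

\begin{lemma}\label{consistency}
Let $N\geq N_0$, let $f\in C^3(\dO)$ have zero mean, let $\gamma\in\R$, and let $(\Gamma_j)$ solve \eqref{discrete} with $f_i=f(\tilde x_i)$. Then
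\begin{equation}\label{strength}
\Big(N\sum_j\Gamma_j^2\Big)^{1/2}\leq C_0\left(\|f\|_{C^0}+|\gamma|+N^{-1/2}\|f\|_{C^1}\right),
\end{equation}
and, for every $\chi\in C^{0,1/2}(\dO)$,
\begin{equation}\label{weak}
\Big|\sum_j\Gamma_j\chi(x_j)-\int_\dO\chi\,S(f,\gamma)\Big|\leq C_0N^{-1/2}\left(\|f\|_{C^3}+|\gamma|\right)\|\chi\|_{C^{0,1/2}}.
\end{equation}
\end{lemma}

\begin{proof}
Since $f$ has zero mean, comparison with its integral gives $|\sum_{i<N}f(\tilde x_i)|\leq C_0\|f\|_{C^1}$. This proves \eqref{strength}.

Let $g=S(f,\gamma)$ and $\Lambda=\|f\|_{C^3}+|\gamma|$. By \eqref{Sbound}, $\|g\|_{C^2}\leq C_0\Lambda$. For each $i$, the periodic function
\[
s\mapsto\frac\pi L\cot\frac{\pi(\tilde s_i-s)}L\,\big(g(s)-g(\tilde s_i)\big)+r(\tilde s_i,s)g(s)
\]
has Lipschitz constant at most $C_0\Lambda$, and its integral is $Bg(\tilde x_i)=2\pi f(\tilde x_i)$. The staggered mesh satisfies $\sum_j\cot(\pi(\tilde s_i-s_j)/L)=0$. Therefore, the Riemann sum of this function at the points $s_j$ equals
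\[
-2\pi\sum_j\frac LNg(x_j)\,K(\tilde x_i-x_j)\cdot n(\tilde x_i).
\]
It follows that the numbers $\Gamma_j-\frac LNg(x_j)$ solve \eqref{discrete} with data bounded by $C_0\Lambda/N$. By Proposition \ref{ADLprop} and the Cauchy--Schwarz inequality,
\[
\sum_j\Big|\Gamma_j-\frac LNg(x_j)\Big|\leq C_0\Lambda N^{-1/2}.
\]
It remains to compare $\int_\dO\chi g$ with its Riemann sum, which gives \eqref{weak}.
\end{proof}

\subsection{Accuracy of the creation step}

Let $\cX$ be the Hilbert space of continuous functions $\chi$ on $\R^2$ such that $\nabla\chi\in H^1$, with the norm
\[
\|\chi\|_\cX^2=\|\nabla\chi\|_{H^1}^2+\Big|\int_\dO\chi\Big|^2.
\]
The embedding $H^1\subset L^4$ and Morrey's inequality give
\begin{equation}\label{morrey}
|\chi(x)-\chi(y)|\leq C_0|x-y|^{1/2}\|\chi\|_\cX,\qquad\|\chi\|_{C^{0,1/2}(\dO)}\leq C_0\|\chi\|_\cX.
\end{equation}
Thus, rapidly decaying measures belong to the dual space $\cX^*$. Since $\nabla K$ is a bounded Fourier multiplier, we also have
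\begin{equation}\label{blob}
\sup_x\|\nabla^jK_\eps(x-\cdot)\|_\cX\leq C_0\eps^{-2-j},\qquad0\leq j\leq3.
\end{equation}

\begin{definition}
Step $k$ of the algorithm is \emph{accurate} if $\|\mu^k-\bar\mu^k\|_{\cX^*}\leq\eps^4$.
\end{definition}

As $\mu^k-\bar\mu^k$ has zero mass, an accurate step satisfies
\begin{equation}\label{accurate}
\Big|\int\chi\,d(\mu^k-\bar\mu^k)\Big|\leq\eps^4\|\nabla\chi\|_{H^1}\quad\text{for all }\chi\in\cX.
\end{equation}
The next proposition reduces accuracy to a bound on the fluctuation
\[
m^k=\xi^k-\one_\Omega\omega^k.
\]

\begin{proposition}\label{static}
Let $C_1>0$. There are $h_0,C>0$, depending only on $\Omega$, $\nu$, $\rho$, $U$ and $C_1$, such that the following holds for $h\leq h_0$ and $N\geq\eps^{-20}$. If
\[
\|v^k-U\|_{H^2}\leq C_1h^{-1}\quad\text{and}\quad\|m^k\|_{\cX^*}\leq\eps^{13/2},
\]
then step $k$ is accurate and $\sum_j(\Gamma^k_j)^2\leq C\eps^{-4}N^{-1}$.
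\end{proposition}

\begin{proof}
We drop the index $k$. The data of \eqref{system} are
\[
f=\big(U+K_\eps*(\one_\Omega\omega)\big)\cdot n+(K_\eps*m)\cdot n,\qquad\gamma=\int_\cC\omega-m(\R^2).
\]
Both terms of $f$ have zero mean, being normal traces of smooth solenoidal fields on $\R^2$. We have $U+K*(\one_\Omega\omega)=v-K*(\one_\cC\omega)$, and this field is bounded by $\|v\|_\infty+C_0\|\omega\|_4\leq Ch^{-1}\leq C\eps^{-2}$. Convolving with $\rho_\eps$ and using \eqref{blob}, we obtain
\[
\|f\|_{C^j}\leq C\eps^{-2-j}\quad(0\leq j\leq3),\qquad|\gamma|\leq C\eps^{-2}.
\]
The bound on the strengths now follows from \eqref{strength}.

Next, \eqref{Sbound}, \eqref{bar} and \eqref{blob} yield $\|S(f,\gamma)-\bar g\|_{L^2(\dO)}\leq C_0\eps^{-2}\|m\|_{\cX^*}$. We decompose
\[
\mu-\bar\mu=m+\big(S(f,\gamma)-\bar g\big)\delta_\dO+\Big(\sum_j\Gamma_j\delta_{x_j}-S(f,\gamma)\delta_\dO\Big).
\]
By \eqref{weak} and \eqref{morrey},
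\[
\|\mu-\bar\mu\|_{\cX^*}\leq C\left(\eps^{13/2}+\eps^{9/2}+N^{-1/2}\eps^{-5}\right)\leq C\eps^{9/2},
\]
which is at most $\eps^4$ when $h$ is small.
\end{proof}

\section{Stability in the energy norm}\label{sec:stab}

We now compare the algorithm with a strong solution, for as long as the steps are accurate. The initial value of this solution need not be $u_0$. The amplification of the initial error will depend only on the quantity \eqref{energy}, and this is what allows us to treat data which slip.

\begin{proposition}\label{stability}
There is $c_0\in(0,1]$, depending only on $\Omega$, $\nu$ and $\rho$, with the following property. Let $u$ be a strong solution, and let $E$ be a bound for \eqref{energy} on the interval $[0,T+1]$. There are $\alpha_0,C>0$, depending only on $\Omega$, $\nu$, $\rho$, $U$, $T$ and $E$, and there are $h_0,C_u>0$, depending also on $u$ and $\omega_0$, such that the following holds whenever
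\[
\|u_0-u(0)\|\leq\alpha_0,\qquad h\leq h_0,\qquad\eps\leq c_0\sqrt h.
\]
If $t_k\leq T$ and the steps $0,\dots,k$ are accurate, then
\begin{equation}\label{H2}
\|v^j-U\|_{H^2}\leq Ch^{-1}\quad\text{for }j\leq k+1,
\end{equation}
and
\begin{multline}\label{error}
\max_{j\leq k}\|b^j-u(t_j)\|+\Big(h\sum_{j\leq k}\|\omega^j-\curl u(t_j)\|^2_{L^2(\Omega)}\Big)^{1/2}\\
\leq C\|u_0-u(0)\|+C_uh^{1/4}.
\end{multline}
\end{proposition}

The error after creation belongs to $\cH$, but it jumps across $\dO$. We measure its regularity by the energy that one step of diffusion dissipates, namely
\begin{equation}\label{D}
D(\Phi)=\frac1h\ip{\Phi-G_h\Phi,\Phi}=\frac1{2h}\iint G_h(x-y)|\Phi(x)-\Phi(y)|^2\,dx\,dy.
\end{equation}
For a field which vanishes in $\cC$, this quantity also penalizes the slip. The properties of $D$ that we need are stated in Lemma \ref{heat}.

\begin{proof}
The letters $C$ and $C_u$ denote various constants with the dependence indicated in the statement, and $h$ is always taken small in terms of all the other quantities. Set
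\[
e^k=w^k-u(t_k)=P\big(v^k-u(t_k)\big)\in\cH,
\]
and
\[
a_k=\|e^k\|,\qquad d_k=D(e^k),\qquad R_k=\|e^k\|_{H^1(\Omega)}+d_k^{1/2}.
\]
By \eqref{smoothing}, we can fix $C_1=C_0(E+1)$ so that $\|G_{h/2}\Phi\|_{H^2}\leq C_1h^{-1}$ whenever $\|\Phi\|\leq E+1$. We will propagate by induction the bounds
\begin{equation}\label{induction}
a_k+h^{1/2}R_k\leq\eta,\qquad\|v^k-U\|_{H^2}\leq C_1h^{-1},
\end{equation}
where $\eta\in(0,1)$ is a small constant with the same dependence as $C$.

Assume that \eqref{induction} holds and that step $k$ is accurate. We drop the index $k$ and we use a prime for the index $k+1$. In particular, $u$ and $\omega_u=\curl u$ are evaluated at time $t_k$ unless otherwise stated, and $u'=u(t_{k+1})$.

\bigskip
\noindent\textbf{Bounds on the sheet and on the velocity.}
In $\Omega$, we have $\omega-\omega_u=\curl e$. Moreover, $\|\omega_u\|_{L^2(\Sigma_\eps)}\leq C_u\eps^{1/2}$, because $\omega_u\in H^1(\Omega)$. Hence
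\[
\|\omega-\omega_u\|_{L^2(\Omega)}\leq C_0R,\qquad\|\omega\|_{L^2(\Sigma_\eps)}\leq C_0R+C_uh^{1/4}.
\]
Since $u$ vanishes on $\dO$, we have $g=e\cdot\tau$. The trace inequality in $\Sigma_{\sqrt h}$ and \eqref{wall} give
\[
\|g\|^2_{L^2(\dO)}\leq C_0\left(h^{-1/2}\|e\|^2_{L^2(\Sigma_{\sqrt h})}+h^{1/2}\|\nabla e\|^2_{L^2(\Omega)}\right)\leq C_0h^{1/2}R^2.
\]
By Lemma \ref{leak}, we conclude that
\begin{equation}\label{sheetbound}
\eps^{-1}\|\zeta\|+h^{-1/4}\|\bar g\|_{L^2(\dO)}\leq C_0R+C_uh^{1/4}.
\end{equation}

The computed velocity is
\[
b=\rho_\eps*(u+e+\zeta)+K_\eps*(\mu-\bar\mu).
\]
By \eqref{accurate} and \eqref{blob}, the derivatives of order $j\leq2$ of the last term are bounded by $C_0\eps^{2-j}$. Testing this term against $\nabla^\perp\psi$, with $\psi\in C_c^\infty(\R^2)$, and using \eqref{accurate} with $\chi=\rho_\eps*\psi$, we see that its $L^2$ norm is at most $C_0\eps^3$. For $q=2,4$, we have $\|\rho_\eps*u-u\|_q\leq C_u\eps$, and Young's inequality gives $\|\rho_\eps*\zeta\|_4\leq C_0\eps^{-1/2}\|\zeta\|$. Together with Ladyzhenskaya's inequality $\|e\|_4\leq C_0(aR)^{1/2}$, this yields
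\begin{align}
\|b-u\|&\leq a+C_0h^{1/2}R+C_uh^{1/2},\label{b2}\\
\|b-u\|_4&\leq C_0(aR)^{1/2}+C_0h^{1/4}R+C_uh^{1/2}\leq C_0(\eta R)^{1/2}+C_uh^{1/2}.\label{b4}
\end{align}
By \eqref{helmholtz} and \eqref{induction}, $\|e\|_{H^2(\Omega)}\leq Ch^{-1}$. Agmon's inequality then gives
\[
\|e\|_\infty\leq C_0\|e\|^{1/2}\|e\|_{H^2(\Omega)}^{1/2}\leq C\eta^{1/2}h^{-1/2}.
\]
Therefore, for $j=0,1,2$,
\begin{equation}\label{binfty}
h^{1/2}\eps^j\|\nabla^jb\|_\infty\leq C_0h^{1/2}\left(\|u\|_\infty+\|e\|_\infty+\eps^{-1}\|\zeta\|+\eps^2\right)\leq C\eta^{1/2}.
\end{equation}
We take $\eta$ so small that the right-hand side is at most one. Then the displacement $hb$ is bounded by $\sqrt h$, so that \eqref{domination} applies to it.

\bigskip
\noindent\textbf{Equation for the error.}
By the fundamental theorem of calculus,
\[
\Theta_\#\bar\mu=\bar\mu-h\dv J,\qquad\text{where }J=\int_0^1(\mathrm{id}+shb)_\#(b\bar\mu)\,ds.
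\]
Since $\dv J=\curl J^\perp$, it follows from \eqref{mean} and Lemma \ref{leak} that
\begin{equation}\label{vprime}
v'=G_h(u+e+\zeta)-h\Pi G_hJ^\perp+G_{h/2}\tilde r,\qquad\tilde r=K*G_{h/2}\left[\Theta_\#(\mu-\bar\mu)\right].
\end{equation}
We write this as
\begin{equation}\label{erroreq}
v'-u'=G_he+F,\qquad F=F_1+F_2+F_3+F_4,
\end{equation}
where
\begin{align*}
F_1&=G_hu-u'-h\Pi G_h(\omega_uu^\perp),&F_3&=G_h\zeta,\\
F_2&=-h\Pi G_h(J-\omega_uu)^\perp,&F_4&=G_{h/2}\tilde r.
\end{align*}

In order to estimate $F_1$, let $Q=\nu\one_\Omega\Delta u-\partial_tu-\omega_uu^\perp$. By \eqref{NS}, this field equals $\nabla(p+\frac12|u|^2)$ in $\Omega$. It is thus orthogonal to $\cH$, and it is bounded in $L^2$ uniformly in time. In the whole plane, the extension of $u$ by zero satisfies
\[
\partial_tu-\nu\Delta u=-\omega_uu^\perp-Q-\nu\,\partial_nu\,\delta_\dO.
\]
Duhamel's formula gives
\begin{equation}\label{F1}
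F_1=\int_0^hG_{h-s}\left[\omega_uu^\perp+Q+\nu\,\partial_nu\,\delta_\dO\right](t_k+s)\,ds-h\Pi G_h(\omega_uu^\perp).
\end{equation}

In order to estimate $F_4$, let $\psi\in C_c^\infty(\R^2)$ and $\chi=(G_{h/2}\psi)\circ\Theta$. By \eqref{binfty}, we have $|\nabla\Theta|\leq C_0h^{1/2}\eps^{-1}$ and $|\nabla^2\Theta|\leq C_0h^{1/2}\eps^{-2}$. The chain rule and \eqref{domination} yield
\[
|\nabla\chi|+|\nabla^2\chi|\leq C_0h^{1/2}\eps^{-2}\,G_h|\nabla\psi|.
\]
As $\ip{\tilde r,\nabla^\perp\psi}=-\int\chi\,d(\mu-\bar\mu)$, we deduce from \eqref{accurate} that
\begin{equation}\label{rtilde}
\|\tilde r\|\leq C_0h^{1/2}\eps^2\leq C_0h^{3/2}.
\end{equation}

\bigskip
\noindent\textbf{Regularity at the next step.}
Below, $\theta$ denotes various quantities of the form
\[
\theta=C_0c_0+C\eta^{1/2}+C_uh^{1/4}.
\]
They can be made as small as we wish by choosing $c_0$, then $\eta$, then $h_0$.

By duality, \eqref{domination} and \eqref{smoothing},
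\[
\|G_{h/2}J\|\leq C_0\|b\,\omega\|_{L^2(\Omega)}+C_0h^{-1/4}\|b\|_\infty\|\bar g\|_{L^2(\dO)}.
\]
Furthermore, by \eqref{b4},
\[
\|b\,\omega\|_{L^2(\Omega)}\leq C_0\|b\|_\infty R+\|b-u\|_4\|\omega_u\|_4+\|u\,\omega_u\|\leq C_0\|b\|_\infty R+C_u(R+1).
\]
In view of \eqref{sheetbound} and \eqref{binfty}, this gives
\begin{equation}\label{J}
h^{1/2}\|G_{h/2}J\|\leq C\eta^{1/2}R+C_uh^{1/4}.
\end{equation}

By \eqref{vprime}, the field $v'-U$ is the image under $G_{h/2}$ of a field whose $L^2$ norm is at most
\[
\|u-U\|+a+\|\zeta\|+h\|G_{h/2}J\|+\|\tilde r\|\leq E+C\eta+C_uh^{3/4}\leq E+1,
\]
for $\eta$ small. This proves the second bound of \eqref{induction} at step $k+1$. It also shows that $a'\leq\|v'-u'\|\leq2E+1$.

We now apply \eqref{smoothing} to each term of $F$. Using \eqref{F1}, \eqref{J}, \eqref{sheetbound} and \eqref{rtilde} in turn, we find
\begin{align*}
\|F_1\|_{H^1}&\leq C_uh^{1/4},&\|F_3\|_{H^1}&\leq C_0c_0R+C_uh^{1/4},\\
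\|F_2\|_{H^1}&\leq C\eta^{1/2}R+C_uh^{1/4},&\|F_4\|_{H^1}&\leq C_0h.
\end{align*}
By \eqref{dissipation}, we also have $\|G_he\|_{H^1}\leq C_0(a+d^{1/2})$. Since $e'=P(v'-u')$, it follows from \eqref{helmholtz} that
\[
R'\leq C_0\big(a+d^{1/2}+(d')^{1/2}\big)+\theta R+C_uh^{1/4}.
\]
When $\theta\leq\frac12$, this implies
\begin{equation}\label{regularity}
\beta(R')^2\leq\frac\beta2R^2+a^2+d+d'+C_uh^{1/2},
\end{equation}
where $\beta\in(0,1]$ depends only on $\Omega$, $\nu$ and $\rho$.

\bigskip
\noindent\textbf{Energy inequality.}
Since $e'$ is the orthogonal projection of $v'-u'$, equation \eqref{erroreq} gives $(a')^2=\ip{G_he,e'}+\ip{F,e'}$. The operator $G_h$ is symmetric and nonnegative, so that
\[
2\ip{G_he,e'}\leq\ip{G_he,e}+\ip{G_he',e'}=a^2+(a')^2-h(d+d').
\]
Therefore,
\begin{equation}\label{identity}
(a')^2-a^2+h(d+d')\leq2\ip{F,e'}.
\end{equation}
We estimate the four contributions to the right-hand side.

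Consider first \eqref{F1}. For $0<s\leq h$, we have $\|G_se'-e'\|\leq h^{1/2}R'$ by \eqref{dissipation}, and $\|G_se'\|_{L^2(\dO)}\leq C_0s^{-1/4}h^{1/2}R'$ by \eqref{wall}. Since $\partial_tu\in L^2(0,T+1;H^1)$, we have $\|u(t_k+s)-u(t_k)\|_{H^1}\leq C_uh^{1/2}$, whence
\[
\|(\omega_uu^\perp)(t_k+s)-(\omega_uu^\perp)(t_k)\|\leq C_uh^{1/2}.
\]
As $\ip{Q,e'}=0$, we conclude that
\[
|\ip{F_1,e'}|\leq C_uh^{3/2}R'+C_uh^{1/2}R'\int_0^hs^{-1/4}\,ds\leq C_uh^{5/4}R'.
\]

Next, $\zeta$ is orthogonal to $e'$ by Lemma \ref{leak}. Thus, by \eqref{sheetbound},
\[
|\ip{F_3,e'}|=|\ip{\zeta,G_he'-e'}|\leq h\left(C_0c_0R+C_uh^{1/4}\right)R'.
\]
By \eqref{rtilde}, we have $|\ip{F_4,e'}|\leq C_0h^{3/2}R'$.

There remains the transport term $F_2$. The function $M=G_{2h}|e'|$ satisfies, by \eqref{dissipation} and \eqref{wall},
\[
\|M\|\leq a',\qquad\|M\|_4\leq C_0(a'R')^{1/2},\qquad\|M\|_{L^2(\dO)}\leq C_0h^{1/4}R'.
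\]
Let $\Phi_s(x)=(G_he')(x+shb(x))$, for $0\leq s\leq1$. By \eqref{domination}, we have $|\Phi_s|\leq C_0M$ and $|\Phi_s-\Phi_0|\leq C_0h^{1/2}|b|M$. By the definition of $J$, the quantity $-h^{-1}\ip{F_2,e'}$ is the average over $s$ of
\[
\int_\Omega\left((\omega-\omega_u)b^\perp\cdot\Phi_s+\omega_u(b-u)^\perp\cdot\Phi_s+\omega_uu^\perp\cdot(\Phi_s-\Phi_0)\right)+\int_\dO\bar g\,b^\perp\cdot\Phi_s.
\]
We call these four terms $I_1,\dots,I_4$. Recall that $a'\leq\min(C,R')$, and note that $\|u-U\|_4\leq C\|\nabla u\|^{1/2}$. H\"older's inequality and the second bound in \eqref{b4} give
\begin{align*}
|I_1|&\leq C_0R\left(|U|a'+\big(\|u-U\|_4+\|b-u\|_4\big)(a'R')^{1/2}\right)\\
&\leq CRa'+C\|\nabla u\|^{1/2}R(a'R')^{1/2}+\theta\big(R^2+(R')^2\big).
\end{align*}
The first bound in \eqref{b4} gives
\begin{align*}
|I_2|&\leq C_0\|\nabla u\|\,\|b-u\|_4(a'R')^{1/2}\leq C_0\|\nabla u\|(aa'RR')^{1/2}+C_uh^{1/4}(R+1)R',\\
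|I_3|&\leq C_uh^{1/2}\left(\|M\|+\|b-u\|_4\|M\|_4\right)\leq C_uh^{1/2}(R+1)R'.
\end{align*}
Finally, by \eqref{sheetbound} and \eqref{binfty},
\[
|I_4|\leq C_0\|b\|_\infty\|\bar g\|_{L^2(\dO)}\|M\|_{L^2(\dO)}\leq C\eta^{1/2}\big(R+C_uh^{1/4}\big)R'.
\]

We insert these bounds in \eqref{identity} and apply Young's inequality. Choosing $c_0$, $\eta$ and $h_0$ so that the quantities $\theta$ are small compared with $\beta$, we obtain
\begin{equation}\label{energyineq}
(a')^2-a^2+h(d+d')\leq\frac\beta8h\big(R^2+(R')^2\big)+h\kappa_k\big(a^2+(a')^2\big)+C_uh^{3/2},
\end{equation}
where $\kappa_k=C(1+\|\nabla u(t_k)\|^2)$. Observe that the choice of $c_0$ involves only constants of type $C_0$.

\bigskip
\noindent\textbf{Conclusion of the proof.}
Let $L_k=a_k^2+\frac58\beta hR_k^2$. Adding $h$ times \eqref{regularity} to \eqref{energyineq}, and increasing $\kappa_k$ by one, we arrive at
\begin{equation}\label{gronwall}
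L_{k+1}+\frac\beta4hR_{k+1}^2\leq L_k+h\kappa_k(L_k+L_{k+1})+C_uh^{3/2}.
\end{equation}
The function $t\mapsto\|\nabla u(t)\|$ is continuous. Hence, for $h$ small, we have $h\kappa_j\leq\frac12$ for all $t_j\leq T$, and $\sum_{t_j\leq T}h\kappa_j\leq C$. Moreover, $hd_0\leq a_0^2$ and $\|e^0\|_{H^1(\Omega)}\leq C_u$, so that $L_0\leq C_0a_0^2+C_uh$. If \eqref{gronwall} holds at the steps $0,\dots,k$, the discrete Gr\"onwall lemma therefore gives
\begin{equation}\label{final}
\max_{j\leq k+1}L_j+h\sum_{j\leq k+1}R_j^2\leq Ca_0^2+C_uh^{1/2}.
\end{equation}

Recall that $a_0=\|u_0-u(0)\|\leq\alpha_0$. For $\alpha_0$ and $h_0$ small, \eqref{induction} holds at step $0$, and \eqref{final} implies the first bound of \eqref{induction} at step $k+1$. The second bound has already been proved. This closes the induction and establishes \eqref{H2}. Estimate \eqref{error} follows from \eqref{final}, \eqref{b2} and the bound $\|\omega^j-\curl u(t_j)\|_{L^2(\Omega)}\leq C_0R_j$.
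\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Let $c_0$ be given by Proposition \ref{stability}. Since $N\geq h^{-10}$ by \eqref{parameters}, Proposition \ref{ADLprop} shows that \eqref{system} is uniquely solvable for $h$ small.

\bigskip
\noindent\textbf{Choice of a strong solution.}
In case (ii), the solution $u$ is itself strong, and we set $\tilde u=u$. In case (i), let $E$ bound \eqref{energy}, on $[0,T+1]$, for all the solutions whose data lie within distance one of $u_0$. Let $\alpha_0$ and $C$ be the corresponding constants of Proposition \ref{stability}. By facts (a) and (b), there is a strong solution $\tilde u$ such that
\[
\|u_0-\tilde u(0)\|\leq\min(1,\alpha_0),\qquad C\|u_0-\tilde u(0)\|+\sup_{t\leq T}\|u(t)-\tilde u(t)\|\leq\frac\alpha2.
\]
In both cases, \eqref{error}, applied to $\tilde u$, shows that the desired bound holds for $h$ small as soon as all the steps with $t_k\leq T$ are accurate. It remains to bound the probability that this fails. From now on, constants may depend on $\tilde u$ and on all the data.

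\bigskip
\noindent\textbf{Small fluctuations imply accuracy.}
Let $A_k$ be the event that $\|m^j\|_{\cX^*}\leq\eps^{13/2}$ for all $j\leq k$, and suppose that $t_k\leq T$. On $A_k$, the steps $0,\dots,k$ are accurate. Indeed, the bound \eqref{H2} holds for $j=0$ when $h$ is small. If it holds for some $j\leq k$, then step $j$ is accurate by Proposition \ref{static}. If the steps $0,\dots,j$ are accurate, then \eqref{H2} holds for $j+1$ by Proposition \ref{stability}.

Proposition \ref{static} also bounds the strengths created at each of these steps. Write $\mu^k=\sum_i\Gamma_i\delta_{X_i}$, the sum running over all the vortices present. Since strengths never change and $h^{-1}\leq\eps^{-2}$, we have on $A_k$
\begin{equation}\label{squares}
\sum_i\Gamma_i^2\leq CN^{-1}+(k+1)C\eps^{-4}N^{-1}\leq C\eps^{-6}N^{-1}.
\end{equation}

\bigskip
\noindent\textbf{Size of the fluctuations.}
Define $\Psi:\R^2\to\cX^*$ by $\Psi(y)=\one_\Omega(y)\delta_y$. We claim that
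\begin{equation}\label{Psi}
\|\Psi(y)-\Psi(y')\|_{\cX^*}\leq C_0(1+|y-y'|).
\end{equation}
If both points lie in $\Omega$, this follows from \eqref{morrey}, and if both lie in $\cC$, there is nothing to prove. If $y\in\Omega$ and $y'\in\cC$, then $\dist(y,\dO)\leq|y-y'|$, and \eqref{morrey} applies again.

We now condition on the history up to the creation of $\mu^k$. The new positions $Y_i=\Theta^k(X_i)+\sqrt{2\nu h}\,Z_i$ are then independent, and
\[
m^{k+1}=\sum_iW_i,\qquad W_i=\Gamma_i\big(\Psi(Y_i)-\mathbb E\Psi(Y_i)\big).
\]
Let $q\geq1$. Comparing $Y_i$ with an independent copy and using \eqref{Psi}, we find that $\mathbb E\|W_i\|_{\cX^*}^{2q}\leq C_q|\Gamma_i|^{2q}$. Independent centered vectors in a separable Hilbert space satisfy
\[
\mathbb E\Big\|\sum_iW_i\Big\|^{2q}\leq C_q\Big(\sum_i\big(\mathbb E\|W_i\|^{2q}\big)^{1/q}\Big)^q,
\]
by symmetrization and the inequalities of Kahane--Khintchine and Minkowski; see \cite[Chapters~4 and~6]{LT}. By \eqref{squares}, Markov's inequality and \eqref{parameters}, we deduce that
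\[
\mathbb P(A_k\setminus A_{k+1})\leq C_q\left(\eps^{-6}N^{-1}\eps^{-13}\right)^q\leq C_qN^{-q/20}.
\]
The initial fluctuation $m^0$ is a sum of $N$ independent centered terms of norm at most $C/N$, so that the same bound holds for the complement of $A_0$.

There are at most $1+T/h\leq CN^{1/10}$ steps. Therefore, they are all accurate with probability at least $1-C_qN^{1/10-q/20}$. Taking $q=20p+2$ completes the proof of the theorem. \qed

\appendix

\section{Estimates on the heat kernel}\label{app}

The following lemma gathers the elementary estimates used in Section \ref{sec:stab}. The form $D$ is defined in \eqref{D}.

\begin{lemma}\label{heat}
Let $h$ be small in terms of $\Omega$, let $0<s\leq2h$, and let $\Phi\in L^2(\R^2)$ and $g\in L^2(\dO)$.
\begin{enumerate}
\item[(1)] For $m=1,2$,
\begin{equation}\label{smoothing}
\begin{gathered}
\|G_s\Phi\|_{H^m}\leq C_0s^{-m/2}\|\Phi\|,\qquad\|G_s\Phi\|_{L^2(\dO)}\leq C_0s^{-1/4}\|\Phi\|,\\
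\|G_s(g\delta_\dO)\|_{H^1}\leq C_0s^{-3/4}\|g\|_{L^2(\dO)}.
\end{gathered}
\end{equation}
\item[(2)] If $s\leq h$, then
\begin{equation}\label{dissipation}
\begin{gathered}
\|G_s\Phi-\Phi\|^2\leq hD(\Phi)\leq\|\Phi\|^2,\qquad\|\nabla G_h\Phi\|^2\leq C_0D(\Phi),\\
\big\|G_{2h}|\Phi|\big\|_4\leq C_0\|\Phi\|^{1/2}D(\Phi)^{1/4}.
\end{gathered}
\end{equation}
\item[(3)] If $s\in\{h/2,h\}$, $x\in\R^2$ and $|z|\leq\sqrt h$, then
\begin{equation}\label{domination}
|G_s\Phi(x+z)|+h^{1/2}|\nabla G_s\Phi(x+z)|\leq C_0\,G_{2s}|\Phi|(x).
\end{equation}
\item[(4)] If $\Phi=0$ in $\cC$, then
\begin{equation}\label{wall}
\|\Phi\|^2_{L^2(\Sigma_{\sqrt h})}+s^{1/2}\big\|G_s|\Phi|\big\|^2_{L^2(\dO)}\leq C_0hD(\Phi).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta(y)=\dist(y,\dO)$. For $x\in\dO$, we have $G_s(x-y)\leq2e^{-\delta(y)^2/8\nu s}G_{2s}(x-y)$. Moreover, $\int_\dO G_{2s}(x-y)\,dx\leq C_0s^{-1/2}$. Since $(G_s|\Phi|)^2\leq G_s(|\Phi|^2)$, it follows that
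\begin{equation}\label{trace}
\big\|G_s|\Phi|\big\|^2_{L^2(\dO)}\leq C_0s^{-1/2}\int|\Phi(y)|^2e^{-\delta(y)^2/16\nu h}\,dy.
\end{equation}
This gives the second bound in \eqref{smoothing}. The first one is standard, and the third one follows from the other two by duality and the identity $G_s=G_{s/2}G_{s/2}$.

The first line of \eqref{dissipation} follows from Plancherel's theorem, because $D$ has the symbol $h^{-1}(1-e^{-\nu h|\xi|^2})$. The double integral in \eqref{D} shows that $D(|\Phi|)\leq D(\Phi)$, and Ladyzhenskaya's inequality then gives the second line.

Estimate \eqref{domination} is a pointwise bound on the kernels, which follows from the inequality $|y+z|^2\geq\frac34|y|^2-3|z|^2$.

For \eqref{wall}, let $y\in\Omega$. When $h$ is small, $\cC$ contains a disk of radius $\sqrt h$ whose points lie within distance $\delta(y)+2\sqrt h$ of $y$. Hence
\[
e^{-\delta(y)^2/16\nu h}\leq C_0\,G_{8h}\one_\cC(y).
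\]
Since $\Phi$ vanishes in $\cC$, we obtain
\begin{align*}
\int|\Phi(y)|^2e^{-\delta(y)^2/16\nu h}\,dy&\leq C_0\iint G_{8h}(x-y)|\Phi(x)-\Phi(y)|^2\,dx\,dy\\
&=2C_0\ip{\Phi-G_{8h}\Phi,\Phi}\leq16C_0hD(\Phi),
\end{align*}
where we have used that $1-t^8\leq8(1-t)$ for $0\leq t\leq1$. The left-hand side controls the first term of \eqref{wall} directly, and the second term by \eqref{trace}.
\end{proof}

\end{document}
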